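# Torsion growth in the homology of compact Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bergeron–Venkatesh torsion growth conjecture, with coefficients in $\mathbb Z$ and in all degrees, for every chain of principal congruence subgroups of a cocompact congruence lattice of Hermitian type. For the same chains we prove Lück's approximation conjecture over every field.

## 1. Introduction

Let $G\subset \mathrm{GL}_r$ be a simply connected semisimple group over $\mathbb Q$. Assume that $G$ is anisotropic over $\mathbb Q$, that no $\mathbb Q$-simple factor is compact over $\mathbb R$, and that the symmetric space $D$ of $G(\mathbb R)$ is Hermitian, of complex dimension $d$. Let $\Gamma\subset G(\mathbb Q)\cap \mathrm{GL}_r(\mathbb Z)$ be a congruence subgroup. Let $\Gamma(N)$ be the kernel of reduction modulo $N$, and put $X(N)=\Gamma(N)\backslash D$.

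Bergeron and Venkatesh [BV, Conjecture 1.3] predict that torsion in homology grows subexponentially in the index in this setting. Lück [Lü2, Conjecture 3.4] predicts that normalized Betti numbers over any field converge to the $L^2$-Betti numbers.

**Theorem A.** *Let $N_1\mid N_2\mid\cdots$ tend to infinity. For every $i\ge0$,*
$$\lim_{j\to\infty}\frac{\log|H_i(\Gamma(N_j),\mathbb Z)_{\rm tors}|}{[\Gamma:\Gamma(N_j)]}=0.\tag{1}$$
*Moreover, uniformly over all fields $F$,*
$$\lim_{j\to\infty}\frac{\dim_F H_i(\Gamma(N_j),F)}{[\Gamma:\Gamma(N_j)]}=\begin{cases}(-1)^d\chi(\Gamma)&i=d,\\0&i\ne d.\end{cases}\tag{2}$$

Here $\chi(\Gamma)$ is the rational Euler characteristic. The theorem includes the rank one groups $\mathrm{SU}(d,1)$ and the Hermitian forms of $E_6$ and $E_7$. It does not treat non-Hermitian groups, non-principal levels or nontrivial coefficients, which the full conjecture of [BV] also covers.

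**Previous results.**

- In characteristic zero, (2) follows from Lück's theorem [Lü1].
- For $N_j=p^j$ and $F$ of the same characteristic $p$, (2) follows from [CE, BLLS] and the vanishing of completed cohomology above degree $d$. That vanishing is due to Scholze [Sc2] in Hodge type and to He [He] in general. We use this case.
- For higher rank lattices, degree one is known. For (2) this is due to Frączyk [Fr] over $\mathbb F_2$ and to Frączyk–Mellick–Wilkens [FMW] in general. For (1) it is due to Abért–Gelander–Nikolov [AGN] for right-angled lattices and to Slutsky [Sl] in general.
- For non-cocompact arithmetic lattices, Abért–Bergeron–Frączyk–Gaboriau [ABFG] prove both statements in degrees below the rational rank.

To my knowledge, the general results on (1) for cocompact lattices thus reached only degree one and its dual degree, and only in higher rank. The analogues of (1) and (2) fail for general closed aspherical manifolds [AOS].

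**Method.** Hamann and Lee [HL], building on [CS, Ko], decompose a Shimura variety along the Hodge–Tate period map at an auxiliary prime $p$. They apply Artin vanishing to affine pieces, and use a genericity condition at $p$ to remove the contributions that could spoil the resulting bound. Their condition concerns $L$-parameters. Theorems of this kind, including the later ones of [YZ], do not bound the size of the non-generic part.

We keep this strategy and change the condition: we ask that a deep congruence subgroup at $p$ act through a *regular character*. This condition is given by an idempotent of a finite group ring, which retains almost all of the cochain complex. Sections 2–5 show that the regular part of cohomology is carried by a single affinoid. Section 6 transfers the resulting vanishing to shallow level at large primes. Section 7 bounds what remains.

## 2. The vanishing theorem

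Fix a prime $p$, an isomorphism $C:=\mathbb C_p\cong\mathbb C$, and an isomorphism $\psi_0:\mathbb Q_p/\mathbb Z_p\to\mu_{p^\infty}$. Put $\zeta_{p^j}=\psi_0(p^{-j})$, and use these roots to trivialize Tate twists. Write $\mathbb B(\rho)$ for the closed disc of radius $\rho$ over $C$, with $\mathbb B=\mathbb B(1)$. Write $\mathbb T=\{|z|=1\}$, and let $\mathbb T_\infty\to\mathbb T$ be its perfectoid $\mathbb Z_p$-cover.

Put
$$\mathfrak g=\operatorname{Lie}G(\mathbb Q_p),\qquad \mathfrak g_0=\mathfrak g\cap M_r(\mathbb Z_p),\qquad K_m=G(\mathbb Q_p)\cap(1+p^mM_r(\mathbb Z_p)).$$
For $1\le h<m$, the map $p^{-m}\log$ identifies $K_m/K_{m+h}$ with the abelian group $\mathfrak g_0/p^h$.

In §§2–5 we assume that the closure of $\Gamma$ in $G(\mathbb Q_p)$ is $K_{m_0}$ for some $m_0\ge2$. By strong approximation, this holds after replacing $\Gamma$ by $\Gamma(p^{m_0})$ with $m_0$ large. Put $X_m=X(p^m)$ and $X=X_{m_0}$. These are smooth projective varieties with ample canonical bundle $\omega$.

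The tower is pulled back, along a finite étale map, from the tower at $p$ of a Shimura variety for $G^{\rm ad}$. In particular, each $X_m$ is defined over a finite extension of $\mathbb Q_p$. We view the $X_m$ as adic spaces over $C$, and $X_\infty=\varprojlim X_m$ as a pro-étale $K_{m_0}$-torsor over $X$.

For large $n$ put
$$k=\lfloor n/3\rfloor,\qquad m=n-k,\qquad A_n=K_m/K_n.$$
The characters of $A_n$ are
$$\chi_{n,\xi}(g)=\psi_0\big(p^{-n}\xi(\log g)\big)\in\mu_{p^k},\qquad \xi\in\mathfrak g_0^\vee \bmod p^k.$$
Call $\xi$ *regular* if it corresponds under the Killing form to a regular element of $\mathfrak g$, not necessarily semisimple. A *tame cover* is a finite étale Galois cover $X'\to X$ whose group is solvable of order prime to $p$. Put $X'_j=X'\times_XX_j$.

**Theorem B.** *Let $\Omega\subset\mathfrak g_0^\vee$ be a compact open $\mathbb Z_p^\times$-stable set of regular elements. Let $e_n\in|A_n|^{-1}\mathbb Z[A_n]$ be the idempotent cutting out the characters $\chi_{n,\xi}$ with $\xi\in\Omega$. There are constants $c,n_0$ such that*
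$$p^c|A_n|e_n\cdot H^i(X'_n,\mathbb Z)=0$$
*for all $n\ge n_0$, all tame covers $X'$ and all $i>d$.*

We use three known facts about the geometric Sen operator of Pan and Rodríguez Camargo.

**(S1)** [RC1, Theorems 1.0.3 and 1.0.4]. Let $\tilde Z\to Z$ be a pro-étale torsor under a compact $p$-adic Lie group $H$, with $Z$ smooth over $C$. On $\tilde Z$ there is a canonical $H$-equivariant linear map
$$\theta:T_Z\otimes\hat{\mathcal O}\to\operatorname{Lie}H\otimes\hat{\mathcal O},$$
functorial in $Z$ and $H$.

**(S2)** [Fa, §§2–3]. There is $c_0=c_0(p)\geq 1$ with the following property. If $Z=\mathbb T$ and $\Lambda$ is a finite free $\mathbb Z_p$-representation of $H$ that is trivial modulo $p^{c_0}$, then $\theta(z\partial_z)$ preserves $\Lambda\otimes\hat{\mathcal O}^+$.

Indeed, Faltings's descent of small representations gives a basis of $\Lambda\otimes\hat{\mathcal O}^+$ over $\mathbb T_\infty$ in which $1\in\mathbb Z_p$ acts by a matrix over $\mathcal O_C\langle z^{\pm1}\rangle$ congruent to $1$ modulo $p^2$. By construction, $\theta(z\partial_z)$ is its logarithm, up to sign.

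**(S3)** [RC2, Theorem 1.1.4]. On $X_\infty$, the map $\theta$ identifies $T_X\otimes\hat{\mathcal O}$ with $\pi_{\rm HT}^*\mathfrak n\subset\mathfrak g\otimes\hat{\mathcal O}$. Here $\pi_{\rm HT}$ is the Hodge–Tate period map to a variety $\mathscr F\!\ell$ of parabolic subalgebras $\mathfrak p_x\subset\mathfrak g_C$, and $\mathfrak n_x$ is the nilradical of $\mathfrak p_x$.

## 3. An affinoid

Through $\wedge^d\theta$, each element of $\wedge^d\mathfrak g^\vee$ gives a section of $\omega\otimes\hat{\mathcal O}$ on $X_\infty$. By (S3), these sections have no common zero.

**Proposition 3.1.** *Let $s_0,\dots,s_b$ span $\wedge^d\mathfrak g^\vee$. For large $l$, the locus $\{|s_j|\le|s_0|\text{ for all }j\}$ in $X_\infty$ is the preimage of an affinoid open subset of $X_l$.*

The approximation below follows the idea of Scholze's substitutes for Hasse invariants [Sc2]. See [LP] for a related use of positivity in mixed characteristic.

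*Proof.* Choose $l$ so that $K_l$ preserves the lattice $\sum\mathbb Z_ps_j$ and acts trivially on it modulo $p^5$. Put $\|s\|=|s|/\max_j|s_j|$.

*Local approximation.* Let $y\in X_l$, with completed residue field $\mathcal H$. Lift the rank one generization of $y$ to a geometric point $\tilde y$ of $X_\infty$. By equivariance, the absolute Galois group of $\mathcal H$ moves $s_j(\tilde y)$ by at most $|p|^5$. Ax's theorem [Ax] says that an element moved by at most $\epsilon$ lies within $|p|^{-p/(p-1)^2}\epsilon$ of the ground field. So there are sections $\sigma_j$ of $\omega$ near $y$ with $\|s_j-\sigma_j\|\le|p|^2$ at $\tilde y$.

The locus where all $\|s_j-\sigma_j\|\le|p|$ is open and $K_l$-stable, and it contains the fibre over $y$. We obtain a finite affinoid cover $\{V_\alpha\}$ of $X_l$ and sections $\sigma_{j,\alpha}\in\omega(V_\alpha)$ with $\|s_j-\sigma_{j,\alpha}\|\le|p|$ over $V_\alpha$. After refining the cover, one of these sections, say $\sigma_\alpha$, has norm $1$ throughout $V_\alpha$. After a further approximation, all these data are defined over a finite extension $L/\mathbb Q_p$.

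*A model.* By Raynaud's theorem and normalization, $X_l$ has a normal projective flat model $\mathcal X/\mathcal O_L$ in which each $V_\alpha$ is the tube of an open subset of the special fibre $\mathcal X_0$. By normality, the functions on the corresponding formal opens are the functions bounded by $1$. Thus the $\sigma_\alpha$ generate a formal line bundle. It algebraizes to a line bundle $\mathcal L$ with generic fibre $\omega$. The $\sigma_{j,\alpha}$ glue modulo $p$ to sections $\bar\sigma_j$ generating $\mathcal L|_{\mathcal X_0}$. These define a map $h:\mathcal X_0\to\mathbb P^b$.

Witaszek [Wi, Theorem 1.2] proves that a line bundle on a proper $\mathcal O_L$-scheme is semiample if it is semiample on both fibres. So a power of $\mathcal L$ is pulled back from an ample bundle under a map $g:\mathcal X\to\mathcal X^*$ with $g_*\mathcal O=\mathcal O$. Since $\omega$ is ample, $g$ is an isomorphism on generic fibres.

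On $\mathcal X_0$, the maps $g$ and $h$ contract the same curves, namely those of $\mathcal L$-degree zero. Also $g$ has geometrically connected fibres. Therefore the image $I$ of $(g,h)$ is finite over $\mathbb P^b$, and $I\to\mathcal X_0^*$ is finite and bijective. The preimage in $I$ of $\{x_0\ne0\}$ is affine. By Chevalley's theorem, its image in $\mathcal X_0^*$ is an affine open subset. The tube of this subset is affinoid. It equals the tube of $\{\bar\sigma_0\ne0\}$, which is the required locus. ∎

## 4. Cohomology theories

Let $\gamma$ act on an abelian group $M$, with $\gamma^{p^2}=1$. Say that $\gamma$ is *$c$-trivial* on $M$ if $p^c(\gamma-1)M=0$. Say that it is *nearly trivial* if this holds with $c$ bounded in terms of $p$ and $d$ only.

In $\mathbb Z[\gamma]/(\gamma^{p^2}-1)$, the element $p^2(\gamma-1)$ is divisible by $(\gamma-1)^2$. So $\gamma$ is $(c+c'+2)$-trivial on an extension of a $c$-trivial module by a $c'$-trivial module. This gives the following principle.

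**(∗)** *In an equivariant first quadrant spectral sequence, near triviality on the terms of total degree $i\le2d$ implies near triviality on the abutment in degree $i$.*

Let $\mathbb D=\{|x-1|\le|p|^{1/p}\}\subset\mathbb G_m$. This is a subgroup containing $\zeta_p$, and
$$|x^{p^k}-1|\le|p|^k\qquad(x\in\mathbb D,\ k\ge1).\tag{3}$$

**Proposition 4.1.** *For each prime power $\ell^s$, allowing $\ell=p$, there is a v-sheaf $\mathcal R$ over $C$ such that the groups $E^i(Z)=H^i(Z_v,\mathcal R)$, for smooth rigid spaces $Z$ and $i\le2d$, have the following properties.*

*(a) If $Z$ is projective and an automorphism $\gamma$ is $c$-trivial on $E^i(Z)$, then it is $(c+1)$-trivial on $H^i(Z(\mathbb C),\mathbb Z/\ell^s)$.*

*(b) If $Z$ is affinoid of dimension $d$ and $i>d$, then $pE^i(Z)=0$.*

*(c) If $\mathbb D$ acts on $Z$, then $\zeta_p\in\mathbb D$ is nearly trivial on $E^i(Z)$.*

*Proof.* For $\ell\ne p$, take $\mathcal R=\mathbb Z/\ell^s$. Then $E^i$ is étale cohomology [Sc3, §§14–15]. Part (a) is the comparison theorem, and (c) follows from $E^i(\mathbb D\times Z)=E^i(Z)$; see [Hu]. Part (b) is rigid analytic Artin vanishing [BM, §7].

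For $\ell=p$ we use a second untilt of $C^\flat$. This is suggested by the $q$-de Rham computation of [BMS] and by de Rham–Fargues–Fontaine cohomology [LV].

Let $\epsilon=(1,\zeta_p,\dots)\in C^\flat$. Choose $\beta\in\bar{\mathbb F}_p\setminus\mathbb F_p$ and put $\epsilon'=1+\beta(\epsilon-1)$. Comparing leading terms shows that $\epsilon'\notin\epsilon^{\mathbb Q_p}$. The element $\sum_{j<p}[\epsilon'^{\,j/p}]$ defines an untilt $C^\sharp$ of characteristic zero, whose Tate module $\mathbb Z_p(1)$ is $\epsilon'^{\,\mathbb Z_p}$ [FF]. Hence the continuous homomorphism
$$q:\mathbb Q_p\to\mathcal O_{C^\sharp}^\times,\qquad q(t)=(\epsilon^t)^\sharp,$$
never takes a nontrivial $p$-power root of unity as a value. Also $|q(t)-1|\to1$ as $|t|\to\infty$. So for each $\zeta\in\mu_{p^2}\setminus\{1\}$, the function $|q(t)-\zeta|$ has a positive lower bound. Multiplying these bounds gives $c_1=c_1(p)$ such that
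$$p^{c_1}(q(t)-1)\in(q(p^2t)-1)\,\mathcal O_{C^\sharp}\qquad\text{for all }t.\tag{4}$$

For a perfectoid space $S$ over $C$, let $S^\sharp$ be the untilt of $S^\flat$ over $C^\sharp$. Put $\mathcal O^{\sharp+}(S)=\mathcal O^+(S^\sharp)$ and $\mathcal R=\mathcal O^{\sharp+}/p^s$. On an affinoid perfectoid $S$, the cohomology of $\mathcal R$ is almost equal to $\mathcal O^+(S^\sharp)/p^s$, placed in degree zero [Sc3, Proposition 8.8]. Almost zero modules are killed by $p$.

(a) Since $|\epsilon'-1|=|\epsilon-1|$, we have $\mathcal O^{\sharp+}/p=\mathcal O^+/p$. The primitive comparison theorem [Sc1, Theorem 5.1] and induction on $s$ show that
$$H^i_{\text{ét}}(Z,\mathbb Z/p^s)\otimes_{\mathbb Z_p}\mathcal O_{C^\sharp}\to E^i(Z)$$
is an almost isomorphism. Now use faithful flatness of $\mathcal O_{C^\sharp}$ over $\mathbb Z_p$.

(b) Noether normalization gives a finite map from $Z$ to the polydisc $\{|z_j-1|\le|p|\}\subset\mathbb T^d$. Pull back the $\mathbb Z_p^d$-torsor $\mathbb T_\infty^d$. The resulting diamond comes from a finite algebra over an affinoid perfectoid. It is therefore affinoid perfectoid, because an integral algebra over a perfectoid ring has a universal perfectoidization [BS, Theorem 10.11]. So $E^i(Z)$ is almost the continuous cohomology of $\mathbb Z_p^d$ with discrete torsion coefficients. This vanishes for $i>d$.

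(c) Let $\varrho$ be rotation of $\mathbb T$ by $\zeta_{p^2}$, and let $S$ be affinoid perfectoid. We have
$$\mathcal O^{\sharp+}(\mathbb T_\infty\times S)/p^s=\bigoplus_{\alpha\in\mathbb Z[1/p]}\big(\mathcal O^+(S^\sharp)/p^s\big)z^\alpha.$$
The generator of the covering group $\mathbb Z_p$ acts on the $\alpha$-summand by $q(\alpha)$. A lift of $\varrho$ acts on it by $q(\alpha/p^2)$. The group cohomology of this summand is killed by $q(\alpha)-1$. By (4), $\varrho$ is $(c_1+1)$-trivial on $H^*((\mathbb T\times S)_v,\mathcal R)$. The Leray spectral sequence over $Z_v$ and (∗) show that $\varrho$ is nearly trivial on $E^i(\mathbb T\times Z)$.

Finally, the map
$$h(z)=1+\frac{\zeta_p-1}{\zeta_{p^2}-1}(z-1)$$
sends $\mathbb T$ into $\mathbb D$, with $h(1)=1$ and $h(\zeta_{p^2})=\zeta_p$. Pull a class $v\in E^i(Z)$ back along $(z,x)\mapsto h(z)x$, apply $\varrho-1$, and restrict to $z=1$. The result is $\zeta_p^*v-v$. This proves (c). ∎

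## 5. Discs in the tower

Let $Y=Y_{n,\xi}\to X_m$ be the $\mu_{p^k}$-torsor obtained from $X_n\to X_m$ by pushing out along $\chi_{n,\xi}$. Put $Y'=X'\times_XY$. Let $\gamma$ be the deck transformation $\zeta_p$. We show that $\gamma$ is nearly trivial on cohomology wherever $\xi\circ\theta$ is bounded away from zero.

**Lemma 5.1.** *Let $W$ be a smooth affinoid. A $\mu_N$-torsor on $\mathbb B\times W$, trivialized along $0\times W$, is locally on $W$ of the form*
$$w^N=u=1+\sum_{j\ge1}u_jt^j,\qquad \|u-1\|<1,$$
*with trivialization $w=1$. The trivialization extends uniquely over $\mathbb B\times W$ if $p\nmid N$, and over $\mathbb B(|p|^{h+2})\times W$ if $N=p^h$.*

*Proof.* A line bundle on $\mathbb B\times W$ is trivial locally on $W$. Indeed, it is trivial on each fibre, since a one-variable Tate algebra over a field is a principal ideal domain. Approximate a generator and its dual by sections over a neighbourhood. After shrinking the neighbourhood, their pairing is at distance less than $1$ from $1$, so it is a unit.

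Kummer theory now gives a unit $u$, which we normalize so that $u(0)=1$. The nonconstant coefficients of such a unit have absolute value less than $1$ at every classical point. So $\|u-1\|<1$ by the maximum principle.

For the last assertion, use the binomial series or $\exp(p^{-h}\log u)$, respectively. The extensions are unique because discs are connected, so they glue. ∎

**Lemma 5.2.** *Suppose $2m\ge n+c_0$. Let $\varphi:\mathbb B\to X_m$ be a map with $\varphi^*Y$ trivial. At every point of $X_\infty(C)$ over $\varphi(0)$,*
$$|\xi(\theta(\varphi'(0)))|\le|p|^{n-c_0}.$$

*Proof.* Extend $\xi$ to a linear form $M_r(\mathbb Z_p)\to\mathbb Z_p$. Put
$$\mathfrak a=\{y\in p^mM_r(\mathbb Z_p):\xi(y)\in p^n\mathbb Z_p\}.$$
Since $\log g\equiv g-1\pmod{p^{2m-1}}$ on $K_m$, the kernel $H\subset K_m$ of $\chi_{n,\xi}$ lies in $1+\mathfrak a$. By hypothesis, $\varphi^*X_\infty$ contains an $H$-torsor through the chosen point.

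Let $G(\mathbb Q_p)$ act on $\mathbb Q_p\oplus M_r(\mathbb Q_p)$ by $g(a,y)=(a,\,gy+a(g-1))$. Put $\Lambda=p^{c_0}\mathbb Z_p\oplus\mathfrak a$. Since $\mathfrak a\cdot\mathfrak a\subset p^{2m}M_r(\mathbb Z_p)\subset p^{c_0}\mathfrak a$, the group $H$ preserves $\Lambda$ and acts trivially on it modulo $p^{c_0}$.

Pull back along $\mathbb T\to\mathbb B$, $z\mapsto z-1$, and apply (S1) and (S2) at $z=1$. We find that $y_0=\theta(\varphi'(0))$ preserves $\Lambda\otimes\mathcal O_C$. It sends $(p^{c_0},0)$ to $(0,p^{c_0}y_0)$. Thus $p^{c_0}y_0\in\mathfrak a\otimes\mathcal O_C$, which gives the bound. ∎

**Proposition 5.3.** *Fix $l>100$, an affinoid open $W\subset X_l$, a vector field $\partial$ on $W$, and $\delta>0$. The following holds for all large $n$. If $\xi\in\mathfrak g_0^\vee$ satisfies $|\xi(\theta(\partial))|\ge\delta$ on the preimage of $W$ in $X_\infty$, then $\gamma$ is nearly trivial on $E^i(Y'|_W)$, for every tame cover $X'$, every $\ell^s$ and every $i\le2d$.*

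*Proof.* Put $\nu=\lfloor k/8\rfloor$. Let $W_j$ be the preimage of $W$ in $X'_j$.

*Step 1: lifting a flow.* By a flow of radius $\rho$ on a finite étale cover $W^*$ of $W$, we mean a map $a:\mathbb B(\rho)\times W^*\to W^*$ with $a(0,\cdot)=\mathrm{id}$ and with derivative $\partial$ at $t=0$. Since $\partial$ is a bounded derivation, $\exp(t\partial)$ defines a flow on $W$ of some radius $\rho_0>0$.

Lifting a flow to a $\mu_N$-torsor $P$ amounts to extending the zero-section trivialization of $a^*P-\mathrm{pr}^*P$. By Lemma 5.1, the flow lifts through any tame cover with no loss of radius. For $h\le100$, it lifts from $W_j$ to $W_{j+h}$ with loss of a factor $|p|^{h+2}$, because this cover is a product of $\mu_{p^h}$-torsors.

So $W_m$ has a flow of radius $\rho_0|p|^{102\lceil m/100\rceil}$. Since $\nu\sim m/16$, this exceeds $|p|^{m+\nu}$ for large $n$. Rescaling gives
$$a:\mathbb B\times W_m\to W_m,\qquad a(0,\cdot)=\mathrm{id},\qquad \partial_ta|_{t=0}=p^{m+\nu}\partial.$$

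*Step 2: the linear term.* By Lemma 5.1, there is an étale cover of $W_m$ by affinoids $S$ such that, on $\mathbb B\times S$, the torsor $a^*Y'$ is
$$w^{p^k}=u=1+u_1t+u_2t^2+\cdots,\qquad\|u_j\|<1.$$
We claim that $|u_1(x)|\ge|p|^{3\nu}$ for all $x\in S(C)$.

Suppose this fails at $x$. For large $n$ we have $k+\nu\ge k+2$ and $2k-4\nu\ge k+2$. So $u(p^{k-2\nu}t,x)\equiv1\pmod{p^{k+2}}$, and this function is a $p^k$-th power. Thus $Y$ is trivial on the disc $\varphi(t)=a(p^{k-2\nu}t,x)$, projected to $X_m$. But $\varphi'(0)=p^{n-\nu}\partial$, so Lemma 5.2 gives $\delta\le|p|^{\nu-c_0}$. This is false for large $n$, which proves the claim. In particular $u_1$ is a unit, with $\|u_1^{-1}\|\le|p|^{-3\nu}$.

*Step 3: an action of $\mathbb D$.* Let $Z$ be the restriction of $a^*Y'$ to $\mathbb B(|p|^{4\nu})\times W_m$. Over $S$, write $t=p^{4\nu}t'$ and $\lambda=p^{4\nu}u_1$. By Step 2,
$$(u-1)/\lambda\equiv t'\pmod{p^\nu}.$$
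So $(u-1)/\lambda$ is a coordinate on the relative unit disc. Consequently
$$Z|_S\cong\{(w,x)\in\mathbb A^1\times S:\ |w^{p^k}-1|\le|\lambda(x)|\}.$$
Here $|p|^k\le|p|^{7\nu}\le|\lambda|<1$. By (3), $\mathbb D$ acts on $Z|_S$ over $S$ by multiplying $w$, and $\zeta_p$ acts as $\gamma$. The same holds after any étale base change of $S$.

By Proposition 4.1(c), $\gamma$ is nearly trivial on the direct images of $\mathcal R$ along $Z_v\to(W_m)_{\text{ét}}$, in degrees at most $2d$. By (∗), it is nearly trivial on $E^i(Z)$. The map $Z\to Y'|_W$ induced by $a$ has an equivariant section, given by $t=0$. So $E^i(Y'|_W)$ embeds equivariantly in $E^i(Z)$. All lower bounds on $n$ depended only on $W$, $\partial$ and $\delta$. ∎

**Proof of Theorem B.** Fix $\xi_0\in\Omega$. It vanishes on $\mathfrak n_x$ exactly when its Killing dual lies in $\mathfrak p_x$. A regular element lies in only finitely many Borel subalgebras, and hence in only finitely many parabolic subalgebras. So only finitely many $x\in\mathscr F\!\ell$ have this property. Choose $s_0\in\wedge^d\mathfrak g^\vee$ nonzero on $\wedge^d\mathfrak n_x$ for each of them. By (S3), $s_0$ and $\xi_0\circ\theta$ have no common zero on $X_\infty$.

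Let $s_1,\dots,s_b$ be a basis of $\wedge^d\mathfrak g^\vee$. The quasicompact space $X_\infty$ is covered by quasicompact open sets of two kinds:

- the increasing family $\{|p^js_1|,\dots,|p^js_b|\le|s_0|\}$, for $j\ge0$;
- the sets $\{|\xi_0(\theta(\partial))|\ge|p|^j\}$, for $j\ge0$ and vector fields $\partial$ on affinoid opens of $X$.

Take a finite subcover and descend it to a finite level $l>100$. Using Proposition 3.1, we obtain a finite affinoid cover of $X_l$ with one distinguished member $V$. Every other member carries a vector field $\partial$ with $|\xi_0(\theta(\partial))|\ge\delta$, for a fixed $\delta>0$. Each $\theta(\partial)$ is bounded, so the same inequalities hold for all $\xi$ near $\xi_0$.

Consider the Čech spectral sequence for the induced cover of $Y'$, in total degree $i$ with $d<i\le2d$. The term $E^i(Y'|_V)$ is killed by $p$, by Proposition 4.1(b). Every other term comes from an affinoid to which Proposition 5.3 applies. So for large $n$, $\gamma$ is nearly trivial on $E^i(Y')$, for all $\ell^s$.

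Now apply Proposition 4.1(a), finite generation of integral cohomology, and compactness of $\Omega$. We obtain $c$ and $n_0$ such that, for all tame covers,
$$p^c(\gamma-1)H^i(Y'_{n,\xi},\mathbb Z)=0\qquad(n\ge n_0,\ \xi\in\Omega,\ i>d).$$

For large $n$, each $\chi=\chi_{n,\xi}$ with $\xi\in\Omega$ is nontrivial. Let $A'\subset A_n$ be its kernel, and choose $g$ with $\chi(g)=\zeta_p$. The space $X'_n/A'$ is open and closed in $Y'$, and $\gamma$ acts on it as $g$. The norm $\sum_{a\in A'}a$ factors through its cohomology. Hence $p^c(g-1)\sum_{a\in A'}a$ kills $H^i(X'_n,\mathbb Z)$.

The idempotent of the Galois orbit of $\chi$ is
$$\frac1{p|A'|}\sum_{j=0}^{p-1}(1-g^j)\sum_{a\in A'}a,$$
and $p|A'|$ divides $|A_n|$. Summing over Galois orbits proves the theorem. ∎

## 6. Large primes

This section is needed only for chains involving infinitely many primes. Let $\Gamma$ be any torsion-free congruence subgroup. Take $p$ large in terms of $G\subset\mathrm{GL}_r$ and $\Gamma$, so that the following standard facts hold.

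- $G$ is semisimple over $\mathbb Z_p$, and $G(\mathbb Z_p)$ is a direct factor of the closure of $\Gamma$ in $G(\mathbb A_f)$.
- The Killing form $\langle\,,\rangle$ is perfect on $\mathfrak g_0$.
- The maps $\log$ and $\exp$ are inverse bijections between the elements of $G(\mathbb Z_p)$ with unipotent reduction and those of $\mathfrak g_0$ with nilpotent reduction. They preserve congruences modulo each $p^n$.

Choose opposite Borel subgroups $B=TU$ and $B^-$ over $\mathbb Z_p$. Write $\mathfrak b_0,\mathfrak u_0$ for the Lie algebras of $B,U$. Choose $f\in\mathfrak g_0$ which, over an unramified splitting extension, is a sum of generators of the negative simple root spaces. Then $f$ is regular. For large $p$, Kostant's section and Lang's theorem show that every regular semisimple $G(\mathbb F_p)$-orbit in $\mathfrak g_0/p$ meets $f+\mathfrak b_0/p$.

In this section $n\ge1$ is arbitrary. The formula
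$$\psi(g)=\psi_0\big(p^{-n}\langle f,\log g\rangle\big)$$
defines a character of $U(\mathbb Q_p)$. It also defines a character of $J=U(\mathbb Z_p)K_n$ that factors through $U(\mathbb Z/p^n)$. For $\ell\neq p$, we view these characters as $\bar{\mathbb F}_\ell$-valued.

**Lemma 6.1.** *Let $y\in f+\mathfrak b_0+p\mathfrak g_0$ and $u\in U(\mathbb Q_p)$. If $\operatorname{Ad}(u)y\in\mathfrak g_0$, then $u\in U(\mathbb Z_p)$.*

*Proof.* Work over an unramified splitting extension. If $u$ is not integral, it has a Cartan decomposition $u=g_1\lambda(p)g_2$ with $g_1,g_2$ integral and $\lambda\ne0$. Integrality of $\operatorname{Ad}(u)y$ forces $\operatorname{Ad}(\bar g_2)\bar y$ to have only nonnegative $\lambda$-weights.

Write $\bar g_2=gwb$, with $g$ in the parabolic of nonnegative $\lambda$-weights, $w$ in the Weyl group, and $b\in B$. The element $\operatorname{Ad}(b)\bar y$ has a nonzero component in every negative simple root space. So $\langle w\alpha,\lambda\rangle\le0$ for all simple roots $\alpha$. Hence $\langle w(2\rho),\lambda\rangle<0$, where $2\rho$ is the sum of the positive roots.

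Let $v$ generate the top exterior power of $\mathfrak u_0$, inside the corresponding exterior power of $\mathfrak g_0$. Then $\bar g_2\bar v$ has a nonzero component of negative $\lambda$-weight. So $\lambda(p)g_2v$ is not integral. But it equals $g_1^{-1}uv=g_1^{-1}v$, a contradiction. ∎

**Proposition 6.2.** *Let $N=N'p^n$ with $p\nmid N'$. For $\ell\ne p$ and $i>d$, the space $H^i(X(N),\bar{\mathbb F}_\ell)$ has no nonzero $(U(\mathbb Z/p^n),\psi)$-eigenvector.*

*Proof.* By strong approximation, $\Pi=\varinjlim_jH^i(X(N'p^j),\bar{\mathbb F}_\ell)$ is a smooth representation of $G(\mathbb Q_p)$. For $j\ge1$, its $K_j$-invariants are the cohomology at level $N'p^j$. Suppose $v\ne0$ is a $(J,\psi)$-eigenvector in $\Pi$. Write $P_H$ for the $\psi$-eigenprojector of a pro-$p$ group $H$.

Let $u\in U(\mathbb Q_p)$ satisfy $P_Juv\ne0$. Then $\psi(g)=\psi(ugu^{-1})$ on $J\cap u^{-1}Ju$. Put $\mathfrak j=\log J=\mathfrak u_0+p^n\mathfrak g_0$. It follows that $f-\operatorname{Ad}(u^{-1})f$ pairs $\mathfrak j\cap\operatorname{Ad}(u^{-1})\mathfrak j$ into $p^n\mathbb Z_p$. Taking dual lattices gives
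$$f-\operatorname{Ad}(u^{-1})f\in(\mathfrak b_0+p^n\mathfrak g_0)+\operatorname{Ad}(u^{-1})(\mathfrak b_0+p^n\mathfrak g_0).$$
Lemma 6.1 now implies $u\in U(\mathbb Z_p)$. So for every compact subgroup $U'\subset U(\mathbb Q_p)$ containing $U(\mathbb Z_p)$,
$$P_JP_{U'}v=[U':U(\mathbb Z_p)]^{-1}v\ne0.\tag{5}$$

Next we use Rodier's compact approximation of Whittaker characters [Ro]. For large $a$ put
$$h=(2\rho^\vee)(p^a),\qquad n'=n+2a,\qquad m'=n'-\lfloor n'/3\rfloor,\qquad K'=h^{-1}K_{m'}h,$$
where $2\rho^\vee$ is the sum of the positive coroots. Then $n\le m'\le2a$. So $U'=K'\cap U$ contains $U(\mathbb Z_p)$, while $K'\cap B^-\subset K_n$ fixes $v$.

Let $\xi=\langle f,\cdot\rangle$. Since $\operatorname{Ad}(h^{-1})f=p^{2a}f$, the character $g\mapsto\chi_{n',\xi}(hgh^{-1})$ of $K'$ equals $\psi$ on $U'$ and is trivial on $K'\cap B^-$. As $K'=U'(K'\cap B^-)$, its eigenprojector sends $v$ to $P_{U'}v$. This is nonzero by (5).

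Thus $\chi_{n',\xi}$ occurs in $H^i(X(N'p^{n'}),\bar{\mathbb F}_\ell)$ for arbitrarily large $n'$. Apply Theorem B to $\Gamma(N'p^2)$, with a set $\Omega$ containing the regular element $\xi$. Together with the universal coefficient theorem, it gives a contradiction. ∎

For a finite group $Q$ and an idempotent $e\in\mathbb Q[Q]$, put $\tau(e)=\dim(e\mathbb Q[Q])/|Q|$.

Now let $Q=G(\mathbb Z/p^n)$. Call a central idempotent $e$ *$\ell$-generic* if it lies in $\mathbb Z_{(\ell)}[Q]$ and every simple $\bar{\mathbb F}_\ell[Q]$-module $\sigma=e\sigma$ has a nonzero $(U(\mathbb Z/p^n),\psi)$-eigenvector. By Proposition 6.2 and Nakayama's lemma, such an $e$ kills $H^i(X(N'p^n),\mathbb Z_{(\ell)})$ for $i>d$. Let $w_G$ be the order of the absolute Weyl group.

**Lemma 6.3.** *For large $p$ and every $n\ge1$, the following hold, with implied constants depending only on $G$.*

*(i) There is an $e$ with $\tau(e)=1-O(1/p)$ that is $\ell$-generic for all $\ell\nmid|G(\mathbb F_p)|$.*

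*(ii) For each $\ell\ne p$ there is an $\ell$-generic $e$ with $\tau(e)\ge1/(2w_G)$.*

*Proof.* *The case $n\ge2$.* The characters of $K_{n-1}/K_n$ are indexed by $y\in\mathfrak g_0/p$. Let $e\in\mathbb Z[1/p][Q]$ cut out those with $y$ regular semisimple. It is central, and $\tau(e)=1-O(1/p)$. We show that it is $\ell$-generic for every $\ell\neq p$.

Decompose $\sigma=e\sigma$ into eigenspaces $\sigma_y$. We claim that the Brauer character of $\sigma$ vanishes at every $u\in U(\mathbb Z/p^n)$ outside $K_{n-1}$.

- If $u\notin K_1$, its reduction is a nontrivial unipotent element. It fixes no regular semisimple $y$, so it permutes the $\sigma_y$ without fixed points.
- Otherwise $u=\exp(p^jz)$, with $1\le j\le n-2$ and $\bar z$ nonzero and nilpotent. Then $[\bar z,y]\ne0$. So for some $g\in K_{n-1-j}$, the commutator $[g,u]\in K_{n-1}$ acts on $\sigma_y$ by a nontrivial scalar. As $g$ preserves $\sigma_y$, the Brauer trace of $u$ on $\sigma_y$ is zero.

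By the claim, the multiplicity of $\psi$ in $\sigma$ is a positive multiple of $\sum_{y\in f+\mathfrak b_0/p}\dim\sigma_y$. This sum is positive, since every regular semisimple orbit meets $f+\mathfrak b_0/p$.

*The case $n=1$.* We use Deligne–Lusztig theory [DM, Chapters 12–14]. Let $G^*$ be the dual group over $\mathbb F_p$. Suppose $s\in G^*(\mathbb F_p)$ is strongly regular, meaning that its centralizer is a maximal torus $T^*$. Its conjugacy class indexes a single irreducible character $R_s$, of degree $|Q|_{p'}/|T^*(\mathbb F_p)|$. This character contains the nondegenerate character $\psi$. Its contribution to $\tau$ is
$$\frac{R_s(1)^2}{|Q|}=\frac{1+O(1/p)}{|T^*(\mathbb F_p)|}.$$

So a conjugation-stable set $\Sigma$ of strongly regular elements gives a central idempotent $e_\Sigma$ with
$$\tau(e_\Sigma)=(1+O(1/p))\,|\Sigma|/|G^*(\mathbb F_p)|.$$
It is rational if $\Sigma$ is stable under powers prime to $|Q|$. Taking all strongly regular elements proves (i).

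For (ii), let $\Sigma$ consist of the semisimple elements whose $\ell'$-part $s_0$ is strongly regular. Fix such an $s_0$, with centralizer $T^*$. By Broué–Michel [BrM], the characters $R_{s_0t}$, for $t\in T^*(\mathbb F_p)$ of $\ell$-power order, form a union of $\ell$-blocks. By the Deligne–Lusztig character formula, they agree on $\ell$-regular elements. This union therefore has just one simple module, which must contain $\psi$. Thus $e_\Sigma$ is $\ell$-generic.

It remains to bound $|\Sigma|$ from below. The maximal tori of $G^*$ have orders $\det(p-w\phi)$, computed on the rational character space. Here $w$ runs over the Weyl group and $\phi$ is the diagram automorphism given by Frobenius. The positive exterior powers of this space have no Weyl invariants, so
$$\sum_w\det(p-w\phi)=w_G\,p^{\operatorname{rank}G}.$$
Hence for some $T^*$, the $\ell$-part of $|T^*(\mathbb F_p)|$ is at most $w_G$. All but a proportion $O(1/p)$ of this torus then lies in $\Sigma$. Each conjugacy class meets the torus in at most $w_G$ points. So $\tau(e_\Sigma)\ge(1-O(1/p))/w_G$. ∎

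## 7. Proof of Theorem A

We may replace $\Gamma$ by any $\Gamma(N_j)$, so assume that it is torsion-free. Triangulate $\Gamma\backslash D$ and lift the triangulation to $X(N)$. Put $Q=\Gamma/\Gamma(N)$.

The simplicial cochain complex $(M^\bullet,\mathrm d)$ of $X(N)$ consists of free $\mathbb Z[Q]$-modules of fixed ranks. Take the simplices as an orthonormal basis. Then $\|\mathrm d\|$ is bounded independently of $N$. For an idempotent $e\in\mathbb Q[Q]$, put $M_e^\bullet=\{x\in M^\bullet:ex=0\}$. The next lemma is a variant of Gabber's torsion bound.

**Lemma 7.1.** *There is a constant $\kappa$, independent of $N$ and $e$, such that*
$$\operatorname{rank}M_e^i+\log|H^i(M_e^\bullet)_{\rm tors}|\le\kappa(1-\tau(e))|Q|.$$

*Proof.* Freeness gives $\operatorname{rank}M^i_e=(1-\tau(e))\operatorname{rank}M^i$. The adjoint $\mathrm d^*$ is integral and commutes with $Q$, so it preserves $M_e^\bullet$.

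Let $\mathrm d:M_e^{i-1}\to M_e^i$ have rank $a$, and let $t$ be the order of the torsion in its cokernel. By Smith normal form, $\wedge^a\mathrm d$ is divisible by $t$. So $t$ divides the integer $\operatorname{tr}\wedge^a(\mathrm d^*\mathrm d|_{M_e^{i-1}})$. This integer is the product of the $a$ positive eigenvalues of $\mathrm d^*\mathrm d$ on $M_e^{i-1}$. Hence $|H^i(M_e^\bullet)_{\rm tors}|\le t\le\|\mathrm d\|^{2a}$. ∎

Fix $i>d$, and put
$$t_\ell=\log|H^i(X(N),\mathbb Z)[\ell^\infty]|,\qquad b_\ell=\dim H^i(X(N),\mathbb F_\ell).$$
It suffices to prove that, along $N=N_j$,
$$\sum_\ell t_\ell=o(|Q|),\qquad\sup_\ell b_\ell=o(|Q|).\tag{6}$$
Indeed, universal coefficients and Poincaré duality show that $H_a$, $H^{a+1}$ and $H^{2d-a}$ have isomorphic torsion. One of $a+1$ and $2d-a$ exceeds $d$, so (6) gives (1). Duality gives (2) outside degree $d$, and the Euler characteristic gives degree $d$.

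Say that $e$ *controls* $\ell$ if $e\in\mathbb Z_{(\ell)}[Q]$ and $e$ kills $H^{>d}(X(N),\mathbb Z_{(\ell)})$. In that case $M_e^\bullet\otimes\mathbb Z_{(\ell)}$ is a direct summand that computes the cohomology above degree $d$, both integrally and modulo $\ell$. Lemma 7.1 gives
$$\sum_{\ell\text{ controlled by }e}t_\ell\le\kappa(1-\tau(e))|Q|,\qquad\sup_{\ell\text{ controlled by }e}b_\ell\le\kappa(1-\tau(e))|Q|.\tag{7}$$

**Case 1: infinitely many primes divide the $N_j$.** Given $\eta>0$, choose a sufficiently large prime $p$ dividing some $N_j$. For all later $j$, Lemma 6.3(i) gives an idempotent with $\tau\ge1-\eta$ controlling every $\ell\nmid|G(\mathbb F_p)|$. By (7), these primes contribute at most $\kappa\eta|Q|$ to each quantity in (6).

Let $\ell$ be one of the finitely many remaining primes. For any $h$, and all large $j$, the level $N_j$ is divisible by $h$ distinct large primes other than $\ell$. Lemma 6.3(ii) gives idempotents $e^{(1)},\dots,e^{(h)}$ controlling $\ell$, supported on distinct direct factors of $Q$. Then $e=1-\prod_a(1-e^{(a)})$ controls $\ell$, and
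$$1-\tau(e)\le\Big(1-\frac1{2w_G}\Big)^h.$$
Since $h$ is arbitrary, $t_\ell$ and $b_\ell$ are $o(|Q|)$. Letting $\eta\to0$ proves (6).

**Case 2: only finitely many primes divide the $N_j$.** Let $S\neq\emptyset$ be the set of primes whose exponent in $N_j$ is unbounded. Replace $\Gamma$ by $\Gamma(N_{j_0})$ with $j_0$ large. By strong approximation, the assumption of §2 then holds at each $p\in S$, and $Q$ is a product of $p$-groups over $p\in S$.

Fix $p\in S$ and write $N=N'p^n$ with $p\nmid N'$. Then $X'=X(N')$ is a tame cover, and $X(N)=X'_n$. The irregular elements have measure zero in $\mathfrak g_0^\vee$. So for any $\eta>0$, we can choose $\Omega$ in Theorem B of measure at least $1-\eta$. For large $n$, the idempotent $e_n$ has $\tau(e_n)\ge1-\eta$ and controls all $\ell\ne p$. By (7),
$$\sum_{\ell\ne p}t_\ell=o(|Q|),\qquad\sup_{\ell\ne p}b_\ell=o(|Q|).$$
If $|S|\ge2$, applying this to two different primes proves (6).

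Suppose finally that $S=\{p\}$, so that $X(N)=X_n$. We must bound $b_p$ and $t_p$. We use two results of He [He].

- The residue fields of a Shimura variety over $\bar{\mathbb Q}_p$ at infinite level at $p$ have perfectoid completion for every rank one valuation extending that of $\bar{\mathbb Q}_p$.
- A pro-finite étale cover with this property, of a smooth proper variety of dimension $d$, has no $\mathbb F_p$-cohomology above degree $d$.

The first property passes to finite étale covers. So $\varinjlim_nH^i(X_n,\mathbb F_p)=0$.

In a $p$-adic analytic tower, the mod $p$ Betti number equals the Iwasawa rank of completed mod $p$ homology times $|Q|$, up to an error $O(|Q|^{1-1/\dim G})$; see [CE] and [BLLS, Theorem 1.1 and §3]. Here that rank is zero. Hence
$$b_p=O(p^{-n}|Q|).\tag{8}$$

The integral element $|A_n|(1-e_n)$ maps $M^\bullet$ into $M^\bullet_{e_n}$. By Theorem B, multiplication by $P=p^c|A_n|$ on $H^i(X_n,\mathbb Z)$ therefore factors through $H^i(M^\bullet_{e_n})$.

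Let $\mathcal T$ be the $p$-primary torsion of $H^i(X_n,\mathbb Z)$. Then $|P\mathcal T|\le|H^i(M^\bullet_{e_n})_{\rm tors}|$. Also $\mathcal T$ is generated by at most $b_p$ elements, so $|\mathcal T/P\mathcal T|\le P^{b_p}$. Since $\log P=O(n)$, Lemma 7.1 and (8) give
$$t_p\le\kappa\eta|Q|+O(np^{-n}|Q|).$$
Let $n\to\infty$ and then $\eta\to0$. This proves (6), and with it Theorem A. ∎
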